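\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\sC}{\mathsf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\inn}{{\mathrm{in}}}
\newcommand{\out}{{\mathrm{out}}}

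\title[Resonances for collinear and conjugate cone points]{Logarithmic curves of resonances for collinear and conjugate cone points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, with multiplicity, the asymptotic positions of all resonances in an arbitrary logarithmic neighborhood of the real axis on a nontrapping conic manifold of finite type. They form quantized strings along curves
$$-\Im\la=\nu_j\log\Re\la+\kappa_j\log\log\Re\la,$$
and obey a linear counting law with bounded remainder. No genericity is assumed. Cone points may be conjugate, and they may be collinear if the intermediate cones are exact and their links satisfy a mild condition. In particular the result holds outside every nontrapping polygon. The finite type hypothesis cannot be dropped: we construct a nontrapping surface with two cone points for which $-\Im\la/\log\Re\la$ accumulates at every point of $[0,\infty)$.
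\end{abstract}

\maketitle

\section{Introduction}

Consider a manifold $X$ of dimension $n\geq2$ with finitely many cone points and with Euclidean ends, and let $\Delta\geq 0$ be its Friedrichs Laplacian. An \emph{edge} is an oriented geodesic from a cone point to a cone point that meets none in between. A \emph{chain} is a sequence of one or more consecutive edges that passes geometrically through each intermediate cone point, so that its cone points are collinear. (Precise definitions are in \S\ref{sec:geometry}.) We make three assumptions.
\begin{itemize}
\item[(N)] \emph{Nontrapping.} There are finitely many chains, and every geodesic ray that meets no cone point escapes to infinity.
\item[(F)] \emph{Finite type.} There are $c_0,m_0>0$ such that a geodesic issuing from a cone point at a small angle $\ep$ to an edge stays, once it has left a fixed neighborhood of that point, at distance at least $c_0\ep^{m_0}$ from all cone points.
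\item[(P)] Whenever a chain passes through a cone point, the metric is of product type near that point. Moreover, either the link is real analytic, or the directions of arrival and departure are not conjugate along any geodesic of length $\pi$ in the link.
\end{itemize}
If no three cone points are collinear then (P) is empty, and (F) holds as soon as no two cone points are conjugate or the metric is analytic. On a flat cone surface, (N) implies both (F) and (P).

Our principal result is the following. Resonances are always counted with multiplicity.

\begin{theorem}\label{thm:main}
Assume \textup{(N)}, \textup{(F)} and \textup{(P)}. There is a sequence, possibly finite or empty, of pairs $(\nu_j,\kappa_j)\in(0,\infty)\times\RR$ and of finite exponential sums
$$F_j(\zeta)=\sum_{0\leq\tau\leq L_j}\gamma_{j,\tau}e^{i\tau\zeta},\qquad L_j>0,\quad \gamma_{j,0}\gamma_{j,L_j}\neq0,\qquad j=1,2,\dots,$$
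with the following properties. The pairs increase strictly in lexicographic order. For every $A>0$ distinct from the $\nu_j$, only finitely many $j$ have $\nu_j<A$, and up to finitely many points the resonances in $\{\Re\la>1,\ \Im\la>-A\log\Re\la\}$ are exactly
\begin{equation}\label{eq:main}
\la=\zeta-i\nu_j\log\Re\zeta-i\kappa_j\log\log\Re\zeta+o(1),\qquad \nu_j<A,\quad F_j(\zeta)=0,\quad\Re\zeta\to+\infty.
\end{equation}
The zeros $\zeta$ of $F_j$ are counted with multiplicity and have bounded imaginary parts. The number of these resonances with $\Re\la\leq x$ is
$$\frac{x}{2\pi}\sum_{\nu_j<A}L_j+O(1).$$
\end{theorem}

To identify the first curve, we attach to each chain $c$ its length $\ell_c$ and an \emph{order} $\sigma_c\in(0,\infty]$, defined in \S\ref{sec:chain}. Roughly, a wave diffracted at both ends of $c$ is damped by $\la^{-\sigma_c}$. The reversed chain is denoted $\bar c$.

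\begin{theorem}\label{thm:first}
In Theorem~\ref{thm:main}, every $\nu_j$ is at least $\nu_*=\min_c\sigma_c/\ell_c$. Moreover:
\begin{enumerate}
\item[(i)] $\sigma_c=(n-1)/2$ if $c$ is a nonconjugate edge;
\item[(ii)] $\sigma_c=1/m$ if $n=2$, $c$ is an edge, and a geodesic leaving at angle $\ep$ to $c$ misses its end by a distance comparable to $\ep^{m-1}$;
\item[(iii)] $\sigma_c=(3n-4)/4$ if $c$ consists of two nonconjugate edges joined by exactly one geodesic of length $\pi$ in the link, this geodesic has nonconjugate ends, and \textup{(F)} holds with $m_0=1$ for the first edge;
\item[(iv)] $\sigma_c=1/2$ for every chain on a flat cone surface.
\end{enumerate}
Suppose that only $c$ and $\bar c$ attain the minimum $\nu_*$, and that both are of the kinds listed. Suppose also that $c$ joins distinct cone points, at each of which turning back is strictly diffractive with nonzero diffraction coefficient. Then $\nu_1=\nu_*$, every other $\nu_j$ is larger, and for some $\mu\neq0$ the first string consists of the simple resonances
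\begin{equation}\label{eq:first}
\la_k=\frac{\pi k}{\ell_c}-i\nu_*\log\frac{\pi k}{\ell_c}+\frac{i}{2\ell_c}\log\mu+o(1),\qquad k\to\infty.
\end{equation}
\end{theorem}

For flat surfaces $\mu$ is given in \eqref{eq:mu}. The exterior of a finite union of disjoint polygons doubles to a flat cone surface, and we call it nontrapping if the double satisfies (N).

\begin{coro}\label{cor:polygon}
The conclusion of Theorem~\ref{thm:main} holds on every flat cone surface satisfying \textup{(N)}, and for each of the Dirichlet and Neumann problems on every nontrapping polygonal exterior. In these cases all $\kappa_j$ vanish, and $\nu_j\geq1/(2\ell)$, where $\ell$ is the length of the longest chain.
\end{coro}

Without (F), the resonances need not lie on any discrete family of logarithmic curves.

\begin{theorem}\label{thm:counter}
There is a smooth conic surface with Euclidean ends and two cone points, satisfying \textup{(N)} and having no chain with more than one edge, with the following property. For every $\nu\in[0,\infty)$ there are resonances $\la_k$ with $\Re\la_k\to\infty$ and $-\Im\la_k/\log\Re\la_k\to\nu$.
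\end{theorem}

The closest earlier result is that of Hillairet--Wunsch \cite{HW}. They assume (N), that no three cone points are collinear, and that no two edges of maximal length $L_0$ end at the same point; the stationary phase argument in \cite[\S8]{HW} also uses nonconjugacy. They show that, for a certain $\Lambda\leq n/(2L_0)$ and any $A<\Lambda$, resonances can occur only near evenly spaced points on curves of slope $(n-1)/(2L_0)$. They conjecture that, at least generically, quantized logarithmic curves carry all resonances in every logarithmic region. Theorem~\ref{thm:main} proves this without genericity and in the presence of collinear and conjugate points, and adds existence and multiplicity. Theorem~\ref{thm:counter} disproves the conjecture in its unrestricted form.

In the noncollinear, nonconjugate case, Baskin--Wunsch \cite{BW} had obtained a logarithmic resonance-free region and Galkowski \cite{Ga} its sharp width. A lower bound $x^{1-\ep}$ for the counting function, under further generic assumptions, is in \cite{Ga,HW}. Burq \cite{Bu} found a family of strings for a single orbit hitting an analytic corner. Newton polygons, which we use in \S\ref{sec:proof}, govern the strings for point interactions \cite{AK} and for delta potentials on the line \cite{DMW}; Cunningham \cite{Cu} treats potentials on the line with several jumps. Geometric diffraction on flat surfaces is analyzed in \cite{FHH}, and Gaussian integrals over orthants like those of \S\ref{sec:first} appear in \cite{BPS}.

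The proof starts from a Fredholm determinant whose zeros are exactly the resonances. It combines the two-body determinant of Casimir theory \cite{KK} with absorbing model problems as in \cite{DV}. Its traces are computed by a monodromy operator, as in \cite{NSZ,HW}. Each chain contributes a degenerate oscillatory integral over an orthant, whose boundary corresponds to rays striking an intermediate cone point. Hypothesis (F) gives a \L ojasiewicz inequality for the phase, and resolution of singularities then gives a complete expansion. These expansions are needed only for real $\la$, since the maximum principle carries them to any logarithmic depth.

We do not know whether (P) can be removed. Nor do we decide in general whether the sequence in Theorem~\ref{thm:main} is infinite. It is infinite for the finite type surfaces of \S\ref{sec:counter}, where we compute every $\nu_j$.

\section{Conic geometry}\label{sec:geometry}

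The setting is that of \cite{BW,HW}. The manifold $X$ has compact boundary $Y$, whose components are the \emph{cone points} (or their \emph{links}). Outside a compact set, $X$ is a finite union of exteriors of Euclidean balls. By \cite[Theorem 1.2]{MW}, in a collar of $Y$ the metric can be written
$$g=dr^2+r^2k(r),$$
with $k(r)$ a smooth family of metrics on $Y$. It is of \emph{product type} where $k$ is independent of $r$. We give $Y$ the metric $k(0)$ and set
$$B=\sqrt{\Delta_Y+(n-2)^2/4}.$$
In the collar we multiply functions by the square root of the volume density. The measure then becomes $dr\,dy$, and
\begin{equation}\label{eq:Lap}
\Delta=-\partial_r^2+r^{-2}Q(r),\qquad Q(0)=B^2-\tfrac14,
\end{equation}
where $Q(r)$ is a smooth family of second order differential operators on $Y$.

In a small collar, $r^2$ is strictly convex along geodesics. A covector is \emph{incoming} or \emph{outgoing} according as $\dot r<0$ or $\dot r>0$. Let $\eta$ be dual to $y$. Along a unit speed geodesic in the collar, $|\eta|_{k(r)}$ varies by a bounded factor and equals $r$ at the point of closest approach. Hence $|\eta|$ is comparable to the distance by which the geodesic misses the cone point.

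An edge $e$ has length $\ell_e$, starts at $y_e\in Y$ and ends at $z_e\in Y$. It is \emph{nonconjugate} if the geodesic starting at $y$ near $y_e$ misses the final cone point by a distance comparable to $|y-y_e|$. A \emph{diffractive geodesic} is one that, on reaching a cone point, may leave it in any direction. If $z_f$ and $y_e$ lie in the same link we speak of a \emph{passage} $f\to e$. The passage is \emph{geometric} if a geodesic of length $\pi$ in $Y$ joins $z_f$ to $y_e$, and otherwise \emph{strictly diffractive}, or \emph{strict}. In the strict case the kernel $\bD(y,z)$ of $e^{-i\pi B}$ is smooth near $(y_e,z_f)$, and its value there is the \emph{diffraction coefficient} \cite{CT}.

A \emph{chain} is a path $c=(e_0,\dots,e_p)$, $p\geq0$, all of whose passages are geometric. By (N), every closed path of edges has a strict passage.

Let us verify the claims made after (P). Limits of geodesics that miss the cone points pass geometrically through them \cite{MW}. So if all chains are single edges, a geodesic starting close to $e$ can approach a cone point only at the end of $e$. Then (F) follows from nonconjugacy, or, for a metric that is analytic up to $Y$, from \L ojasiewicz's inequality for the final value of $\eta$ as a function of $y$. On a flat surface (P) is clear. There the geodesics starting at $y_e\pm\ep$ converge, as $\ep\downarrow0$, to a geodesic that follows a chain and then escapes. Developing it in the plane gives (F) with $m_0=1$.

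We use two known facts about $E(t)=\sin(t\sqrt\Delta)/\sqrt\Delta$.

\begin{prop}[\cite{MW,FW}; see also {\cite[\S2]{HW}}]\label{prop:MW}
\leavevmode
\begin{enumerate}
\item Singularities of $E(t)$ propagate along diffractive geodesics. In particular, let $\psi$ be a compactly supported cutoff, locally constant near $Y$. Then $\psi E(t)\psi$ is a smooth function of $t$, with values in the bounded operators on $L^2$, on any open interval of positive times containing no length of a diffractive geodesic with both ends in $\supp\psi$.
\item If $y,y'$ lie in the same link and are not joined by a geodesic of length $\pi$, and $r,r'>0$ are small, then near $t=r+r'$ the kernel $E(t,r,y,r',y')$ is conormal to $\{t=r+r'\}$.
\end{enumerate}
\end{prop}

\section{Analytic preliminaries}\label{sec:prelim}

For $A>0$ let
$$\Omega_A=\{\Re\la>\la_A,\ |\Im\la|<A\log\Re\la\},$$
with $\la_A$ large. A family of functions or operators is \emph{tempered} if its norm is $O(|\la|^N)$ for some $N$, and \emph{negligible} if it is $O(|\la|^{-N})$ for all $N$. We write $\equiv$ for equality modulo negligible terms. Wavefront sets are semiclassical, with $h=1/\Re\la$, and are taken over the interior $X^\circ$.

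\begin{defi}
A function of large real $\la$ belongs to $\cL$ if, for every $N$, it is a finite linear combination of monomials $\la^{-s}(\log\la)^l$, $s\in\mathbb Q$, $l\in\mathbb N_0$, modulo $O(\la^{-N})$. The numbers $s$ that occur are its \emph{exponents}. We use the same notation for functions with values in $L^2$ or $C^\infty$.
\end{defi}

\subsection{Model operators}
Let $\Delta_\theta$ be the Laplacian, complex scaled far out in the ends by a small fixed angle, and let $P=\Delta_\theta-\la^2$. This is a Fredholm family of index zero, and its characteristic values in $\Omega_A$ are the resonances, with multiplicity \cite[Chapter 4]{DZ}.

Fix $a>0$, much smaller than the width of the collar and so small that edges meet $\{r\leq4a\}$ only in their initial and final segments. Put
$$\cA=\{a/2<r<2a\},\qquad\Sigma=\{r=a\}.$$
Let $W_0\geq0$ be smooth, positive exactly on $\{r<a/2\}$, and equal to $1$ near $Y$. Let $W_1\geq0$ be smooth, positive exactly outside $\{r\leq2a\}$, and equal to $1$ outside $\{r<3a\}$. With $V_j=i\la^2W_j$, define
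$$P_\inn=P-V_1,\qquad P_\out=P-V_0,\qquad P_0=P-V_0-V_1.$$
These operators are also Fredholm of index zero. Let $P_\bullet$ denote any one of them.

\begin{lemma}\label{lem:prop}
Let $P_\bullet u=f$, with $u,f$ tempered along a sequence in $\Omega_A$. Then $\WF u\setminus\WF f$ consists of unit covectors over a fixed compact subset of $X$, at which the $W_j$ occurring in $P_\bullet$ vanish. The backward geodesic from such a covector stays in $\WF u$ until it meets $\WF f$ or a cone point. If it meets a cone point near which $f$ is negligible, then some backward diffractive continuation lies in $\WF u$.

Moreover, the inverses $R_\inn=P_\inn^{-1}$, $R_\out=P_\out^{-1}$ and $G=P_0^{-1}$ exist and are holomorphic and tempered in $\Omega_A$.
\end{lemma}

\begin{proof}
Over $X^\circ$ this is elliptic regularity and propagation for a symbol with nonpositive imaginary part \cite[Chapter 6 and Appendix E]{DZ}. The logarithmic imaginary part of $z=h^2\la^2$ does no harm. Indeed, if $h^2P_\bullet=h^2\Delta_\theta-z(1+iW)$, we apply those results to the operator $h^2\Delta_\theta+(1+iW)hD_t$ and the locally tempered function $e^{-itz/h}u$.

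Near a cone point, take $\ep$ small and a cutoff $\psi(t)$ equal to $1$ for $t\leq10\ep$ and to $0$ for $t\geq11\ep$. Set
\begin{equation}\label{eq:Rep}
R_\ep=\int_0^\infty\psi(t)e^{i\la t}E(t)\,dt.
\end{equation}
The product of $R_\ep$ and $\Delta-\la^2$, in either order, is $I-\int_0^\infty(\psi''+2i\la\psi')e^{i\la t}E(t)\,dt$. By Proposition~\ref{prop:MW}, the last integral is negligible when cut off to $\{r<2\ep\}$ on both sides. Let $\chi_\ep$ be supported in that set and equal to $1$ for $r\leq\ep$. If $(\Delta-\la^2)u\equiv0$ there, then
\begin{equation}\label{eq:tip}
u\equiv R_\ep[\Delta,\chi_\ep]u\quad\text{on }\{r<\ep\}.
\end{equation}
By the same proposition, $R_\ep$ moves wavefront set forward along diffractive geodesics. This proves the assertion about cone points.

If the last statement failed, there would be a sequence with $\|u\|=1$ and $P_\bullet u\equiv0$. A point of $\WF u$ would give an infinite backward diffractive geodesic, contained either in $\{r\leq2a\}$ or in a compact set free of cone points. Convexity and (N) exclude this, so $\WF u=\emptyset$. Then $u$ is negligible near infinity by ellipticity. It is negligible near $Y$ by \eqref{eq:tip} or, if $V_0$ is present, by the boundedness of $(\Delta-(1+i)\la^2)^{-1}$. This contradicts $\|u\|=1$.
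\end{proof}

Define
\begin{equation}\label{eq:ST}
\begin{aligned}
S&=R_\inn-G=-GV_0R_\inn=-R_\inn V_0G,\\
T&=R_\out-G=-GV_1R_\out=-R_\out V_1G.
\end{aligned}
\end{equation}
On $\cA\times\cA$ their kernels are annihilated by $\Delta-\la^2$ in each variable. They are therefore smooth there, with wavefront set in the unit covectors. Applying Lemma~\ref{lem:prop} to both factors in \eqref{eq:ST} gives, over $\cA\times\cA$:
\begin{itemize}
\item[(S)] If $(q,q')\in\WF'S$, then a diffractive geodesic runs from $q'$ to $q$ within $\{r\leq2a\}$ and meets $\{r\leq a/2\}$. In particular $q'$ is incoming and $q$ is outgoing.
\item[(T)] If $(q,q')\in\WF'T$, then a geodesic runs from $q'$ to $q$, avoids $\{r<a/2\}$ and leaves $\{r<2a\}$. In particular $q$ is incoming if $|\eta(q)|$ is small.
\end{itemize}

\subsection{The determinant}
Let $\chi(r)$ equal $1$ near $\{r\leq a\}$ and be supported in $\{r<2a\}$. Put
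$$\sC=[\Delta,\chi],\qquad K=-\sC T\sC S.$$
For every $s$, $K$ is a tempered map from $L^2$ to $H^s$ functions supported in $\supp d\chi$. Its singular values therefore satisfy
\begin{equation}\label{eq:schatten}
\sum_j s_j(K)^{1/2}\leq|\la|^{C_A}\quad\text{in }\Omega_A.
\end{equation}

\begin{prop}\label{prop:det}
The resonances in $\Omega_A$ are the zeros of $D(\la)=\det(I-K(\la))$, with multiplicity.
\end{prop}

\begin{proof}
We have $P=P_\inn GP_\out-V_0GV_1$. Since $G\sC G=\chi G-G\chi$,
$$V_0GV_1=V_0G\sC GV_1,\qquad V_1GV_0=-V_1G\sC GV_0.$$
The first identity gives
$$P\,R_\out P_0R_\inn=I+V_0G\sC TP_0R_\inn.$$
The factor $R_\out P_0R_\inn$ is holomorphic and invertible, and $\sC T$ is of trace class. By Gohberg--Sigal theory \cite[Appendix C]{DZ}, the resonances are the zeros of the determinant of the right side. By cyclicity this determinant is $\det(I-\sC TP_0S)$. Finally the second identity gives $TP_0S=R_\out V_1GV_0R_\inn=-T\sC S$.
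\end{proof}

We may multiply $K$ on the right by a cutoff in $C_c^\infty(\cA)$ equal to $1$ near $\supp d\chi$ without changing its nonzero eigenvalues, and we do so from now on.

\section{Restriction and extension}\label{sec:restriction}

In this section and the next two, $\la$ is real. Amplitudes of Fourier integral operators are classical, that is, they have expansions in integer steps of $\la^{-1}$.

Fix $\eta_0>0$ so small that geodesics with $|\eta|\leq3\eta_0$ on $\Sigma$ meet $\{r<a/4\}$. Identify $\Sigma$ with $Y$, and let $\cR_\pm u=e^{\mp i\la a}u|_\Sigma$. The WKB construction gives Fourier integral operators $\cE_\pm:L^2(Y)\to C^\infty(\cA)$, microlocalized in $|\eta|<2\eta_0$, such that $(\Delta-\la^2)\cE_\pm\equiv0$ and $\cR_\pm\cE_\pm\equiv I$ microlocally on $|\eta|\leq\eta_0$. The range of $\cE_+$ is outgoing and that of $\cE_-$ is incoming. For fixed smooth $f$, $\cE_\pm f$ is $e^{\pm i\la r}$ times a classical symbol with leading term $f$.

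We also use uniqueness for the microlocal Cauchy problem (cf.\ \cite[\S7]{HW}). Let $u$ be a tempered solution on $\cA$, and let $|\eta|<\eta_0$. If the incoming ray through $(y,\eta)\in T^*\Sigma$ is not in $\WF u$, then $u\equiv\cE_+\cR_+u$ microlocally along the outgoing one. The same holds with the roles reversed.

Let $\Pi_e^+$ and $\Pi_e^-$ be microlocal cutoffs on $Y$, equal to the identity near $(y_e,0)$ and $(z_e,0)$ respectively. Their supports may be taken as small as later arguments require. Put $\Pi^\pm=\sum_e\Pi_e^\pm$ and
$$\cS=\cR_+S\sC\cE_-,\qquad\cT=-\cR_-T\sC\cE_+,\qquad\cT_e=\Pi_e^-\cT\Pi_e^+,\qquad M=\sum_e\cT_e\cS.$$
By (T), $\Pi^-\cT\Pi^+\equiv\sum_e\cT_e$. By (S), the part of $\cS$ connecting different links is negligible.

\begin{lemma}\label{lem:reduce}
For each $k\geq1$ we have $\tr K^k\equiv\tr M^k$. Moreover, some power of $K$ is equal, modulo a negligible operator, to $M^k$ multiplied on both sides by tempered operators.
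\end{lemma}

\begin{proof}
Let $\Gamma\subset S^*X^\circ$ be the union of the edges. Set $S'=\cE_+\Pi^+\cR_+S$ and $T'=\cE_-\Pi^-\cR_-T$. These operators satisfy (S) and (T). By uniqueness, there is a neighborhood $U$ of $\Gamma$ such that $\WF'(S-S')$ and $\WF'(T-T')$ contain no pair $(q,q')$ with $q\in U$.

Let $K'=-\sC T'\sC S'$. Then $K^k-K'^k$ is a sum of products, each containing a factor $S-S'$ or $T-T'$. The wavefront relation of such a product consists of the endpoints of diffractive geodesics that pass over $\supp d\chi$ outside $U$. Closed diffractive geodesics lie in $\Gamma$, so this relation misses the diagonal. Thus $\tr K^k\equiv\tr K'^k$, and $\tr K'^k\equiv\tr M^k$ by cyclicity.

The geodesic through a point outside $\Gamma$ escapes in at least one direction without meeting a cone point. This is an open condition. By compactness, for points over $\supp d\chi$ outside $U$, it leaves the collars for good within a uniform time. Each factor $K$ accounts for a length bounded below, so $K^q(K^{k+1}-K'^{k+1})K^q\equiv0$ for $q$ large. It remains to note that
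\[K'^{k+1}\equiv\sC\cE_-\,M^k\,\Pi^-\cT\Pi^+\cR_+S.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:edge}
The operator $e^{-i\la\ell_e}\cT_e$ is a Fourier integral operator of order zero, associated with the Poincar\'e map along $e$ from $T^*\Sigma$ to $T^*\Sigma$. It is elliptic at the point corresponding to $e$, and its phase vanishes there.
\end{lemma}

\begin{proof}
Let $f$ be microlocalized near $(y_e,0)$, and let $u=-R_\out\sC\cE_+f$. Near the initial segment of $e$, the functions $u$ and $(1-\chi)\cE_+f$ solve the same equation and vanish microlocally for $r<a$. Hence they agree microlocally. Further along $e$, $u$ solves the homogeneous equation, and $G\sC\cE_+f$ has no wavefront set on the final segment. So $\cT_e$ is a composition of extension and restriction operators between finitely many hypersurfaces transverse to $e$. The accumulated phase is $\ell_e-2a$, and the normalization of $\cE_+$ and $\cR_-$ adds $2a$.
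\end{proof}

We choose $a$ so that no edge has a focal point of the geodesics issuing from its initial cone point at distance $a$ from its end. This excludes only countably many values. The image of the zero section under the Poincar\'e map is then the graph of $d\phi_e$, for a function $\phi_e$ with $\phi_e(z_e)=0$. For smooth $f$,
\begin{equation}\label{eq:edge}
\cT_ef(z)\equiv e^{i\la(\ell_e+\phi_e(z))}\tilde f(z;\la),
\end{equation}
where $\tilde f$ is a classical symbol of order zero. Near $z_e$ its leading term is a nonvanishing function times the pullback of $f$ by a local diffeomorphism. The ray through $z$ misses the final cone point by a distance comparable to $|d\phi_e(z)|$.

\section{Passage through a cone point}\label{sec:passage}

We first check that $\cS$ takes the incoming data of a solution to its outgoing data.

\begin{lemma}\label{lem:scatter}
Let $u$ be tempered and locally in the domain of $\Delta$ on $\{r<2a\}$. Suppose that, modulo $O(\la^{-N})$ in $L^2$, we have $(\Delta-\la^2)u=0$ there and $u=\cE_-f_-+\cE_+f_+$ on $\cA$, with $f_\pm$ tempered and microlocalized in $|\eta|<\eta_0$. Then $\cS f_-=f_++O(\la^{C-N})$, with $C$ independent of $N$.
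\end{lemma}

\begin{proof}
Up to errors of the stated size, near $\Sigma$,
$$u=\chi u=R_\inn\sC u=G\sC u+S\sC\cE_-f_-+S\sC\cE_+f_+.$$
The last term is negligible by (S), and the middle term is outgoing. The first term is incoming near $\Sigma$, because its source lies in $r>a$ and the rays that move inward are absorbed by $W_0$. Now compare outgoing parts.
\end{proof}

\subsection{Strict passages}

\begin{prop}\label{prop:strict}
If $f\to e$ is strict, then $\Pi_e^+\cS\Pi_f^-\equiv\Pi_e^+d\,\Pi_f^-$, where $d$ has a smooth kernel $d(y,z;\la)$ that belongs to $\cL$ with values in $C^\infty$. Near $(y_e,z_f)$ we have $d=-i\bD+O(\la^{-1/2})$.
\end{prop}

\begin{proof}
Take $\ep=3a$ in \eqref{eq:Rep}. Applied to data in $\cA$, the error $P_\inn\chi_\ep R_\ep-I$ has only outgoing wavefront set, lying in $r\geq2a$. By Lemma~\ref{lem:prop}, $R_\inn\equiv R_\ep$ locally on $\cA\times\cA$.

Consider pairs of covectors near the outgoing ray at $y_e$ and the incoming ray at $z_f$. There $G$ has no wavefront set, and only times near $r+r'$ contribute to $R_\ep$. By Proposition~\ref{prop:MW}(2), $S$ is microlocally $e^{i\la(r+r')}$ times a symbol. Composing with $\sC\cE_-$ by stationary phase, we obtain a smooth kernel $d$ that agrees microlocally with $\cS$ and satisfies
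\begin{equation}\label{eq:symbol}
(\la\partial_\la)^jd=O(\la^{C})\quad\text{in }C^\infty,
\end{equation}
with $C$ independent of $j$ and of the seminorm.

To obtain the expansion we use Proposition~\ref{prop:quasi} in the appendix. For test functions $v,v'$ supported near $z_f,y_e$, it shows that $\langle dv,v'\rangle$ has an expansion in the monomials $\la^{-k}(\log\la)^l$, $k\geq0$, $l\leq l_k$, with leading term $-i\langle e^{-i\pi B}v,v'\rangle$. By \eqref{eq:symbol} and interpolation, this expansion can be differentiated in $\la$. Hence
$$d_N=\prod_{k\leq N}(\la\partial_\la+k)^{l_k+1}d$$
is $O(\la^{-N-3/4})$ when tested against $v'\otimes v$. By uniform boundedness the same bound holds locally in some negative Sobolev space. Interpolating with \eqref{eq:symbol} gives $d_N=O(\la^{-N-1/2})$ in $C^\infty$. Integrating this Euler equation in $\la$ gives the expansion of $d$ in $C^\infty$. We finally cut $d$ off near $(y_e,z_f)$.
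\end{proof}

\subsection{Cone points of product type}
Here $\cS$ is explicit, as in \cite{CT,Ya}. Write the Hankel functions as
$$H^{(1),(2)}_\nu(x)=\sqrt{2/(\pi x)}\;e^{\pm i(x-\nu\pi/2-\pi/4)}\,m_\pm(\nu^2,x).$$
For $s=\nu/x\in[0,1/2]$, Debye's expansion \cite{Ol} expresses $m_\pm$ as
$$\exp\big(\pm ix(\sqrt{1-s^2}+s\arcsin s-1)\big)$$
times a classical symbol in $x$, smooth in $s^2$, with leading term $(1-s^2)^{-1/4}$. The phase is smooth in $s^2$ as well. Thus, near the zero section,
$$Z_\pm=m_\pm(B^2,\la a)$$
are elliptic Fourier integral operators of order zero. Their canonical transformations fix the zero section pointwise, and their phases vanish on it. On fixed smooth functions, $Z_\pm$ has an expansion in powers of $\la^{-1}$ whose coefficients are polynomials in $B^2$, starting with $I$.

Apply Lemma~\ref{lem:scatter} to the exact solutions $\sqrt r\,J_B(\la r)f$. Microlocally in $|\eta|<\eta_0$, we get
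\begin{equation}\label{eq:product}
\cS\equiv-iZ_+e^{-i\pi B}Z_-^{-1}.
\end{equation}
The three factors commute. In particular, at a strict passage through such a point, the expansion of $d$ has no logarithms.

For $\eta\neq0$, the canonical transformation of $e^{-i\pi B}$ is the homogeneous unit speed geodesic flow on $Y$ for time $\pi$, which we call $\Xi$. That of \eqref{eq:product} is the same flow for time $\pi-2\arcsin(|\eta|/a)$. This is the Poincar\'e map of the geodesics crossing $\{r<a\}$.

\section{Propagation along a chain}\label{sec:chain}

For a chain $c=(e_0,\dots,e_p)$, set
$$\cT_c=\cT_{e_p}\cS\,\cT_{e_{p-1}}\cdots\cS\,\cT_{e_0},\qquad I_c(b)=e^{-i\la\ell_c}\iint\cT_c(z,y)\,b(z,y)\,dz\,dy.$$
We use coordinates $y_j,z_j$ centered at $y_{e_j},z_{e_j}$, so that $(z,y)=(z_p,y_0)$. The next result says that the distribution $I_c$ has a complete expansion with coefficients supported at the origin.

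\begin{prop}\label{prop:chain}
There are functions $m_{c,\alpha}\in\cL$ such that for each $N$ there is $N'$ with
\begin{equation}\label{eq:chain}
I_c(b)=\sum_{|\alpha|<N'}m_{c,\alpha}(\la)\,\partial^\alpha b(0)+O\big(\la^{-N}\|b\|_{C^{N'}}\big).
\end{equation}
The exponents of the $m_{c,\alpha}$ have a positive lower bound independent of $\alpha$.
\end{prop}

\begin{defi}
The \emph{order} $\sigma_c$ is the infimum of these exponents, and is $\infty$ if there are none.
\end{defi}

We begin by writing $I_c$ as an oscillatory integral. By (P), \eqref{eq:product} and Lemma~\ref{lem:edge},
\begin{equation}\label{eq:factor}
e^{-i\la\ell_c}\cT_c\equiv U_p\,e^{-i\pi B}\,U_{p-1}\cdots e^{-i\pi B}\,U_0.
\end{equation}
Here $U_j$ is $e^{-i\la\ell_{e_j}}\cT_{e_j}$, multiplied on the left by $-iZ_+Z_-^{-1}$ if $j<p$. It is a Fourier integral operator of order zero with a nondegenerate phase $\varphi_j(z_j,y_j,\theta_j)$. We have $\varphi_j(0)=0$ and $d\varphi_j(0)=0$, and the amplitude is supported near $0$. Let $\Psi_j$ be its canonical transformation. Then $\Psi_p\Xi\Psi_{p-1}\cdots\Xi\Psi_0$ is the Poincar\'e map of the geodesics that follow $c$ while missing its intermediate cone points.

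Near the origin, the kernel of $e^{-i\pi B}$ at the $j$-th passage is a smooth function plus finitely many oscillatory integrals with nondegenerate homogeneous phases and classical symbols. In polar coordinates $(t,\omega)$ for the phase variables, each phase is $t\psi_j(y_j,z_{j-1},\omega)$, and we may assume that $\partial_y\psi_j$ and $\partial_z\psi_j$ do not vanish. If the link is analytic, we choose the coordinates and $\psi_j$ analytic. In the nonconjugate case we take $\psi_j$ to be a branch of $\dist(y,z)-\pi$, with no variable $\omega$. In both cases the Taylor coefficients of $\psi_j$ at $y=z=0$ are analytic in $\omega$.

The symbols have expansions in powers $t^s$, $s\in\frac12\mathbb Z$. Negative powers can be raised by integration by parts in $t$, with $t^{-1}$ producing $\log t$, and integrals over $0\leq t\leq1$ are smooth. So, for any $N'$, the kernel is a $C^{N'}$ function plus finitely many terms
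\begin{equation}\label{eq:link}
\int\!\!\int_0^\infty e^{it\psi_j(y,z,\omega)}\beta(y,z,\omega)\,t^s(\log t)^l\,dt\,d\omega,\qquad0\leq s\leq s_0,\quad l\in\{0,1\}.
\end{equation}
Here $\beta\in C_c^\infty$, while $s_0$ and the phases are independent of $N'$.

Insert this in \eqref{eq:factor} and substitute $t=\la\rho_j$. Since $\partial_y\psi_j\neq0$ and $\partial_y\varphi_j$ is small, integration by parts in $y_j$ lets us restrict to small $\rho_j$. We obtain finitely many integrals with compactly supported amplitudes, weights $\rho_j^{s_j}(\log\rho_j)^{l_j}$, and phases
\begin{equation}\label{eq:Phi}
\Phi(w,\omega)=\sum_{j=0}^p\varphi_j(z_j,y_j,\theta_j)+\sum_{j\in\mathcal J}\rho_j\psi_j(y_j,z_{j-1},\omega_j),\qquad w=(y,z,\theta,\rho),\quad\rho_j\geq0.
\end{equation}
The set $\mathcal J\subset\{1,\dots,p\}$ lists the passages at which a term \eqref{eq:link} was chosen. The prefactors are monomials in $\la$ and $\log\la$ whose growth is bounded independently of $N'$.

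Let $\nabla_b$ be the gradient formed from $\partial_y,\partial_z,\partial_\theta,\partial_\omega$ and the $\rho_j\partial_{\rho_j}$.

\begin{lemma}\label{lem:loj}
There are $c_1>0$ and $m_1\geq1$ such that $|\nabla_b\Phi|\geq c_1|w|^{m_1}$ for small $w$, uniformly in $\omega$.
\end{lemma}

\begin{proof}
Put $\ep=|\nabla_b\Phi|$, which we may assume small. We show by induction on $p$ that $|w|\leq C\ep^\delta$ for some $\delta>0$. If a passage is missing from $\mathcal J$, then $\Phi$ is the sum of the phases of two shorter chains, in separate variables, and the induction hypothesis applies. So let $\mathcal J=\{1,\dots,p\}$. Deleting the term $\rho_j\psi_j$ changes $\nabla_b\Phi$ by $O(\rho_j)$. Hence, for $p\geq1$, it suffices to bound a single $\rho_j$ by a positive power of $\ep$. We may thus assume that all $\rho_j>\ep^\gamma$, where $\gamma=1/(2p+2)$.

Let $\eta_j=-\partial_y\varphi_j$ and $\xi_j=\partial_z\varphi_j$. Since $\varphi_j$ is nondegenerate and $\partial_\theta\varphi_j=O(\ep)$,
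\begin{equation}\label{eq:pseudo}
(z_j,\xi_j)=\Psi_j(y_j,\eta_j)+O(\ep),\qquad|\theta_j|\leq C(|y_j|+|\eta_j|+\ep).
\end{equation}
The other components of $\nabla_b\Phi$ give $\eta_0,\xi_p=O(\ep)$ and, for $1\leq j\leq p$,
$$\eta_j=\rho_j\partial_y\psi_j+O(\ep),\qquad\xi_{j-1}=-\rho_j\partial_z\psi_j+O(\ep),\qquad|\psi_j|+|\partial_\omega\psi_j|=O(\ep/\rho_j).$$
So $|\xi_{j-1}|$ is comparable to $\rho_j$. By nondegeneracy of $t\psi_j$ and homogeneity of $\Xi$,
$$(y_j,\eta_j)=\Xi(z_{j-1},\xi_{j-1})+O(\ep^{1-\gamma}).$$
On a ball of radius comparable to $\ep^\gamma$ about $(z_{j-1},\xi_{j-1})$, the map $\Xi$ has Lipschitz constant $O(\ep^{-\gamma})$. It follows inductively that
$$\Psi_j\Xi\cdots\Xi\Psi_0(y_0,0)=(z_j,\xi_j)+O(\ep^{1-j\gamma}).$$
These errors are $O(\ep^{1/2})$, so the true orbit does stay in those balls.

The geodesic issuing from the first cone point at $y_0$ therefore passes within $O(\ep^{1/2})$ of the last one. By (F), $|y_0|\leq C\ep^{1/(2m_0)}$, where we may take $m_0\geq1$. By \eqref{eq:pseudo} the same bound holds for $z_0$, $\xi_0$ and $\theta_0$. This finishes the case $p=0$, and for $p\geq1$ it bounds $\rho_1$.
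\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Lemma~\ref{lem:loj} allows us to apply Lemma~\ref{lem:osc} to each integral with phase \eqref{eq:Phi}. Given $N$, take $N'$ large. By part (2) of that lemma, we may replace $b$ and the $C^{N'}$ parts of the kernels by their Taylor polynomials at the origin, with an error $O(\la^{-N}\|b\|_{C^{N'}})$. By part (3), the resulting integrals belong to $\cL$. Since $N$ is arbitrary, the functions $m_{c,\alpha}=I_c((z,y)^\alpha/\alpha!)$ belong to $\cL$, and \eqref{eq:chain} holds.

By part (1), $m_{c,\alpha}$ changes negligibly if the monomial is cut off to $|y|\lesssim\la^{-\delta}$, with $\delta>0$ independent of $\alpha$. The operator \eqref{eq:factor} is uniformly bounded on $L^2$. Hence $m_{c,\alpha}=O(\la^{-\delta(n-1)/2})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Write $D=\sum_{k\geq0}(-1)^kD_k$, where $D_k=\tr\Lambda^kK$. Each $D_k$ is a polynomial in $\tr K,\dots,\tr K^k$, given by Newton's identities.

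\subsection{The determinant on the real axis}
By Lemma~\ref{lem:reduce},
\begin{equation}\label{eq:trace}
\tr K^k\equiv\sum\tr\big(\cT_{e_k}\cS\cdots\cT_{e_1}\cS\big),
\end{equation}
summed over the closed paths $e_1\to\dots\to e_k\to e_1$. Cut such a path at its strict passages into chains $c_1,\dots,c_q$, and let $\tau$ be its length. By Proposition~\ref{prop:strict}, its contribution is $e^{i\la\tau}$ times the result of applying $I_{c_1}\otimes\dots\otimes I_{c_q}$ to a product of kernels $d$. By Proposition~\ref{prop:chain}, the contribution therefore lies in $e^{i\la\tau}\cL$, and its exponents satisfy
\begin{equation}\label{eq:lower}
s\geq\sigma_{c_1}+\dots+\sigma_{c_q}\geq\nu_*\tau.
\end{equation}
It follows that $D_k$ has an expansion in terms $\la^{-s}(\log\la)^le^{i\la\tau}$, where $s\geq\nu_*\tau$ and $\tau$ is a sum of $k$ edge lengths.

\begin{lemma}\label{lem:tail}
For every $N$ there are $k_0$ and $\la_0$ such that $|D_k(\la)|\leq\la^{-Nk}$ for all $k\geq k_0$ and real $\la\geq\la_0$.
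\end{lemma}

\begin{proof}
By (N), every sufficiently long path has two strict passages. So for a fixed large $k$, each non-negligible term of $M^k$ contains a factor $d\,\cT_c\,d'$. By \eqref{eq:chain}, for any $N$ this factor is within $O(\la^{-N})$ of an operator whose rank is bounded independently of $\la$. By Lemma~\ref{lem:reduce}, there is then a fixed power $K^q$ such that for each $N$ there is $R$ with $s_{R+1}(K^q)\leq\la^{-N}$ for large $\la$.

Let $\mu_j$ be the eigenvalues of $K$, in order of decreasing modulus. Weyl's inequalities and \eqref{eq:schatten} give
$$|\mu_j|^{qj}\leq\la^{CqR-N(j-R)}\quad(j>R),\qquad\sum_j|\mu_j|^{1/2}\leq\la^C,$$
with $C$ independent of $N$. Consequently, for each $N$ there is $k_1$ with $\sum_{j>k_1}|\mu_j|\leq\la^{-2N}$ for large $\la$. Since $D_k$ is the $k$-th elementary symmetric function of the $\mu_j$,
$$|D_k|\leq(1+\la^{2C})^{k_1}\la^{-2N(k-k_1)}\qquad(k\geq k_1),$$
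and the lemma follows.
\end{proof}

Adding the expansions of the $(-1)^kD_k$ gives a formal series
\begin{equation}\label{eq:formal}
\sum_\tau c_\tau(\la)e^{i\la\tau}=\exp\Big(-\sum_{k\geq1}\frac1k\tr K^k\Big),\qquad c_0=1.
\end{equation}
The $\tau$ form a discrete subset of $[0,\infty)$, and only finitely many $k$ contribute to each $c_\tau$. Discard those $\tau$ for which the formal series $c_\tau$ vanishes. For the others, write its leading term as
$$\gamma_\tau\la^{-s_\tau}(\log\la)^{l_\tau},\qquad\gamma_\tau\neq0.$$
A nonzero trigonometric sum does not tend to zero. Lemma~\ref{lem:tail} therefore shows that every exponent in $D_k$ is at least $Nk$ when $k\geq k_0$. Hence
\begin{equation}\label{eq:superlinear}
s_\tau\geq\nu_*\tau,\qquad s_\tau/\tau\to\infty\quad\text{as }\tau\to\infty.
\end{equation}

\subsection{Leaving the real axis}
Let $f$ be holomorphic in $\Omega_{4A}$, with $|f|\leq M_1$ on the disc of radius $3A\log x$ about a large $x>0$, and $|f|\leq M_0\leq M_1$ on its real diameter. For $|t|\leq A\log x$, the harmonic measure of the diameter at $x+it$, in the half-disc containing that point, is at least $1-\frac4\pi\arctan\frac13>\frac12$. Thus
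\begin{equation}\label{eq:two}
|f(x+it)|\leq(M_0M_1)^{1/2}.
\end{equation}

In $\Omega_{4A}$ we have $|D_k|\leq|\la|^{Ck}$ by \eqref{eq:schatten}. Lemma~\ref{lem:tail}, with $N$ large, and \eqref{eq:two} give $|D_k|\leq|\la|^{-k}$ in $\Omega_A$ for all $k\geq k_0$. For $k<k_0$, apply \eqref{eq:two} to the difference between $D_k$ and a long partial sum of its expansion. This difference is $O(|\la|^C)$ in $\Omega_{4A}$, with $C$ independent of the number of terms. So the expansion of $D_k$ holds throughout $\Omega_A$.

By \eqref{eq:superlinear}, for any sufficiently large $\tau_*$ we conclude that
\begin{equation}\label{eq:D}
D(\la)=\sum_{\tau\leq\tau_*}\big(\gamma_\tau+o(1)\big)E_\tau(\la),\qquad E_\tau=\la^{-s_\tau}(\log\la)^{l_\tau}e^{i\la\tau},
\end{equation}
uniformly as $\la\to\infty$ in $\Omega_A$. Additive errors $o(1)$ have been absorbed in the term $E_0=1$.

\subsection{The Newton polygon}
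Let $\tau_0=0$. Given $\tau_{j-1}$, stop if no larger $\tau$ remains. Otherwise let $(\nu_j,\kappa_j)$ be the lexicographic minimum over $\tau>\tau_{j-1}$ of
$$\Big(\frac{s_\tau-s_{\tau_{j-1}}}{\tau-\tau_{j-1}},\ -\frac{l_\tau-l_{\tau_{j-1}}}{\tau-\tau_{j-1}}\Big).$$
By \eqref{eq:superlinear} the minimum is attained, at finitely many $\tau$. Let $\tau_j$ be the largest of them. Put $L_j=\tau_j-\tau_{j-1}$ and
$$F_j(\zeta)=\sum\gamma_\tau e^{i(\tau-\tau_{j-1})\zeta},$$
summed over $\tau_{j-1}$ and the minimizers. The pairs $(\nu_j,\kappa_j)$ increase strictly. By \eqref{eq:superlinear}, $\nu_1\geq\nu_*>0$, and $\nu_j\to\infty$ if the sequence is infinite.

Introduce the variables
$$w_j=\la+i\nu_j\log\la+i\kappa_j\log\log\la.$$
By convexity of the polygon, for $\tau'\in\{\tau_{j-1},\tau_j\}$ and every $\tau$,
\begin{equation}\label{eq:ratio}
E_\tau/E_{\tau'}=e^{i(\tau-\tau')w_j}\,\varepsilon_{j,\tau}(\la),
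\end{equation}
where $\varepsilon_{j,\tau}=1$ if $\tau$ occurs in $F_j$, and $\varepsilon_{j,\tau}\to0$ otherwise. In $\Omega_A$ we have $\Im(w_{j+1}-w_j)\to+\infty$, and $\Im w_j\to+\infty$ if $\nu_j>A$.

Let $H$ be large. Suppose that $\Im w_j\leq-H$ and $\Im w_{j+1}\geq H$, where a condition is omitted if its variable is undefined. Use \eqref{eq:ratio} with index $j$ for $\tau<\tau_j$, and with index $j+1$ for $\tau>\tau_j$. It shows that the term $\tau_j$ dominates \eqref{eq:D}, so $D\neq0$. All large zeros in $\Omega_A$ therefore lie in the disjoint strips $|\Im w_j|<H$, $\nu_j<A$. On $|\Im w_j|\leq H+1$,
$$D/E_{\tau_{j-1}}=F_j(w_j)+o(1).$$

The zeros of $F_j$ lie in a horizontal strip, and $L_jx/(2\pi)+O(1)$ of them have real part in $[0,x]$ \cite{La}. In particular, for small $\ep$, the components of the $\ep$-neighborhood of the zero set have diameter $O(\ep)$. Outside that neighborhood, $|F_j|$ is bounded below on $|\Im\zeta|\leq H+1$. This follows from Hurwitz's theorem, because the real translates of $F_j$ form a normal family with no zero limit.

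Rouch\'e's theorem, for each small $\ep$, now matches the large zeros of $D$ in the $j$-th strip with the zeros $\zeta$ of $F_j$, with multiplicity, so that $w_j(\la)=\zeta+o(1)$. Solving for $\la$ gives \eqref{eq:main}. Since $\Re\la=\Re\zeta+o(1)$, the counting law follows. By Proposition~\ref{prop:det}, this proves Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:first} and Corollary~\ref{cor:polygon}}\label{sec:first}

We have already shown that $\nu_j\geq\nu_*$. In each of the cases (i)--(iv) we now prove that, with the stated $\sigma_c$ and some $\delta>0$,
\begin{equation}\label{eq:lead}
I_c(b)=\la^{-\sigma_c}\big(\mu_c\,b(0)+O(\la^{-\delta})\big),\qquad\mu_c\neq0.
\end{equation}

\subsection{One or two edges}
For a single edge, \eqref{eq:edge} reduces $I_c$ to an integral with phase $\phi_e$. In case (i) its critical point is nondegenerate, and stationary phase gives \eqref{eq:lead}. In case (ii) we have $\phi_e=\pm z^m$ in a suitable coordinate, and $\int_\RR e^{\pm iz^m}dz\neq0$ for every $m\geq2$.

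In case (iii), the leading term \eqref{eq:link} has no variable $\omega$, and has $s=(n-2)/2$, $l=0$ and $\beta(0)\neq0$. Both edges are nonconjugate, so for small $\rho$ we may apply stationary phase in all variables but $\rho$. This gives
$$\la^{-(n-1)+n/2}\int_0^\infty e^{i\la\Phi_1(\rho)}\rho^{(n-2)/2}\,\tilde b(\rho;\la)\,d\rho,$$
where the leading part of $\tilde b(0;\la)$ is a nonzero multiple of $b(0)$. At the critical point, $\Phi_1'=\psi_1$ and $|y_0|$ is comparable to $\rho$. As in Lemma~\ref{lem:loj}, the geodesic issuing at $y_0$ passes within $O(|\psi_1|)$ of the last cone point. Since $m_0=1$, we get $\Phi_1''(0)\neq0$, while $\Phi_1(0)=\Phi_1'(0)=0$. The integral therefore has exact order $\la^{-n/4}$ when $b(0)\neq0$, and $\sigma_c=n-1-n/4$. The other terms \eqref{eq:link} have smaller $s$ or an extra factor $\psi_1$, and the regular part of the kernel contributes $O(\la^{1-n})$. All of these are of lower order.

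\subsection{Flat surfaces}
In the plane, the solution
$$e^{i\pi/4}(\la/2\pi)^{1/2}\int e^{i\la(x_1\cos\theta+x_2\sin\theta)}f(\theta)\,d\theta$$
has outgoing data $Z_+f$ and incoming data $iZ_-f(\cdot+\pi)$ about the origin. Moving the origin to $(\ell,0)$ multiplies $f$ by $e^{i\la\ell\cos\theta}$. A neighborhood of an edge develops in the plane. So, in angular coordinates centered at $y_e$ and $z_e$, microlocally near the edge,
$$\cT_e\equiv Z_-\,ie^{i\la\ell_e\cos\theta}\,Z_+^{-1}.$$

Orient the links coherently along $c$. Let $J_j\subset\RR$ be the union of the half-lines $\pm[0,\infty)$ over those signs for which $y_{e_j}=z_{e_{j-1}}\pm\pi$. Since $B=|D_y|$, the kernel of $e^{-i\pi B}$ at the $j$-th passage is $\frac1{2\pi}\int_{J_j}e^{it(\theta_j-\theta_{j-1})}dt$ plus a smooth function. By \eqref{eq:product}, the term of $I_c(b)$ in which no smooth part is chosen is
$$i\Big(\frac\la{2\pi}\Big)^p\int_{J_1\times\dots\times J_p}\int\exp i\la\Big(\sum_{j=0}^p\ell_{e_j}(\cos\theta_j-1)+\sum_{j=1}^p\rho_j(\theta_j-\theta_{j-1})\Big)\,\tilde b\,d\theta\,d\rho.$$
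Here $\tilde b$ is classical, is supported near the origin, and has leading value $b(0)$ there. Stationary phase in $\theta$ leaves the phase $q(\rho)+O(|\rho|^4)$, where
$$q(\rho)=\sum_{j=0}^p\frac{(\rho_{j+1}-\rho_j)^2}{2\ell_{e_j}},\qquad\rho_0=\rho_{p+1}=0.$$

The form $q$ is positive definite. In polar coordinates for $q$, with the square root of the phase as radial variable, we obtain an expansion in powers of $\la^{-1/2}$. Its leading term is proportional to the solid angle of $J_1\times\dots\times J_p$. If every $J_j$ is $\RR$, that term is the leading term of $i\int e^{i\la\ell_c(\cos\theta-1)}\tilde b\,d\theta$. Choosing a smooth part splits the chain, and gives an expansion of the same kind that is $O(\la^{-1})$. Hence \eqref{eq:lead} holds with $\sigma_c=1/2$ and
$$\mu_c=e^{i\pi/4}\Big(\frac{2\pi}{\ell_c}\Big)^{1/2}\mathsf p_c,\qquad\mathsf p_c=\frac{\int_{J_1\times\dots\times J_p}e^{-q}\,d\rho}{\int_{\RR^p}e^{-q}\,d\rho}\in(0,1].$$

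\subsection{The first string}
Assume the hypotheses of the last part of Theorem~\ref{thm:first}. In \eqref{eq:formal}, keep only the terms with $s=\nu_*\tau$. By \eqref{eq:lower} this operation respects products. Only closed paths made of copies of $c$ and $\bar c$ contribute such terms, and these paths are the iterates of $c\bar c$.

Let $\bD,\bD'$ be the diffraction coefficients at the two ends of $c$, and set $\mu=-\mu_c\mu_{\bar c}\bD\bD'$. By \eqref{eq:lead} and Proposition~\ref{prop:strict}, the $q$-th iterate contributes $x^q$, where $x=\mu\la^{-2\sigma_c}e^{2i\la\ell_c}$. If it has $k$ edges, it occurs $k/q$ times in \eqref{eq:trace}. The terms kept thus add up to
$$\exp\Big(-\sum_{q\geq1}x^q/q\Big)=1-x.$$
Therefore $\nu_1=\nu_*$, $\kappa_1=0$, $F_1(\zeta)=1-\mu e^{2i\ell_c\zeta}$, and no other side of the polygon has slope $\nu_*$. This proves \eqref{eq:first} and completes the proof of Theorem~\ref{thm:first}.\qed

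On a circle of length $\alpha$, summing the Fourier series gives $\bD(y,y)=-i\alpha^{-1}\cot(\pi^2/\alpha)$. So on a flat surface, with cone angles $\alpha,\alpha'$ at the ends of $c$,
\begin{equation}\label{eq:mu}
\mu=\frac{2\pi i\,\mathsf p_c^2}{\ell_c\,\alpha\alpha'}\cot\frac{\pi^2}{\alpha}\cot\frac{\pi^2}{\alpha'}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:polygon}]
On a flat surface neither the $I_c$ nor the kernels $d$ contain logarithms. Hence all $l_\tau$ and all $\kappa_j$ vanish, and $\nu_*=1/(2\ell)$ by (iv).

For a polygonal exterior, let $\iota$ be the involution of the double, and make all choices $\iota$-invariant. The Neumann and Dirichlet resonances are the zeros of the determinants of $I-K$ on even and odd functions. The relevant traces are $\frac12(\tr K^k\pm\tr\iota K^k)$. As in \eqref{eq:trace}, $\tr\iota K^k$ is a sum over paths $e_1\to\dots\to e_k\to\iota e_1$. Such a path, followed by its image, is closed, and so it has a strict passage. Its contribution therefore has the same form as before. The eigenvalue bounds in Lemma~\ref{lem:tail} pass to invariant subspaces, and the rest of \S\ref{sec:proof} is unchanged.
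\end{proof}

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

We place a weak lens between two cone points, compute all the $\nu_j$ when it focuses to finite order, and let that order tend to infinity.

\subsection{The lens}
Let $\omega\in C^\infty(\RR)$ be even, positive away from $0$, and equal to $1$ outside $[-1,1]$. For large $L$ put $O_\pm=(\pm L,0)\in\RR^2$ and $u_0(x)=|x-O_-|$. Let $\psi$ be the function supported in $[-1,1]$ with
$$\psi'(s)=\frac{2s(\omega(s)-1)}{\sqrt{L^2+s^2}}.$$
On the strip $|x_1|\leq1$, solve $|\nabla u_1|=1$, $\partial_1u_1>0$, with $u_1(0,s)=u_0(0,s)+\psi(s)$. Take $\beta(x_1)$ equal to $0$ near $-1$ and to $1$ near $1$, and set $u=u_0+\beta(u_1-u_0)$. Let $g_\omega$ be $|\nabla u|^2dx^2$ in the strip and Euclidean elsewhere.

Suppose $\omega$ ranges over a bounded set in $C^5$ and $L$ is large enough. Then $g_\omega$ is Euclidean outside $[-1,1]\times[-2,2]$ and within $O(1/L)$ of the Euclidean metric in $C^2$. A geodesic crosses this rectangle at most once and is deflected by $O(1/L)$. So all geodesics escape, and none returns to $O_\pm$ after leaving it.

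In the strip, the geodesics from $O_-$ are the gradient lines of $u$. They emerge along the lines through $(0,s)$ whose unit direction has second component $(2\omega(s)-1)s/\sqrt{L^2+s^2}$. Such a line meets $O_+$ only if $s=0$. For small $s$ it misses $O_+$ by a distance comparable to $|s|\omega(s)$.

Let $X_\omega$ be the double cover of $(\RR^2,g_\omega)$ branched at $O_\pm$. It has two Euclidean ends and two flat cone points of angle $4\pi$. Its edges are the two lifts of the axis and their reverses, all of the same length $\ell\in[L,3L]$. At each passage the angle is $0$ or $2\pi$, so all passages are strict and (N) holds.

\begin{prop}\label{prop:allnu}
Let $m$ be even, and let $\omega$ vanish to order exactly $m-2$ at $0$. Then $X_\omega$ satisfies \textup{(F)}, and
$$\nu_k=\frac{2k-1}{m\ell},\qquad k=1,2,\dots.$$
\end{prop}

\begin{proof}
Let $e$ be a lift of the axis. The miss distance shows that $\phi_e$ vanishes to order exactly $m$. So does $\phi_{\bar e}$, since the order of contact between the zero section and its image is unchanged when the Poincar\'e map is inverted. This gives (F).

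On the circle of length $4\pi$,
$$-i\bD(y,z)=-\frac1{4\pi}\sec\frac{y-z}2.$$
This changes sign under a shift by $2\pi$. By \eqref{eq:product}, so does the full expansion of $d$. A closed path changes sheet an even number of times, so all choices of sheets contribute equally to \eqref{eq:trace}. With $M_0=4\,d\,\cT_{\bar e}\,d\,\cT_e$ we obtain $\tr K^{2k}\equiv2\tr M_0^k$, and the odd traces are negligible. Thus in \eqref{eq:formal},
$$c_{2k\ell}\,e^{2ik\ell\la}\sim(-1)^k\tr\Lambda^kM_0.$$

Up to a nonzero constant, this trace equals
$$\int\det\big(d(y_i,z'_j)\big)\det\big(d(y'_i,z_j)\big)\prod_{i=1}^k\cT_e(z_i,y_i)\,\cT_{\bar e}(z'_i,y'_i)\;dy\,dz\,dy'\,dz'.$$
Let $V$ be the Vandermonde polynomial in $k$ variables. By antisymmetry, $\det(d(y_i,z'_j))$ is $V(y)V(z')$ times a smooth classical symbol. The leading value of that symbol at $0$ is a nonzero multiple of $\det(\partial_y^i\partial_z^j\bD(0,0))_{0\leq i,j<k}$. Since
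$$\sec\frac\theta2=\int_\RR\frac{e^{t\theta}}{\cosh\pi t}\,dt,$$
this is a nonzero multiple of a Hankel determinant of a positive density, and so it does not vanish.

Integrate in $y$ and $y'$ using \eqref{eq:edge}. This preserves antisymmetry, to all orders in $\la^{-1}$. In coordinates in which $\phi_e=\pm z^m$ and $\phi_{\bar e}=\pm z'^m$, we are left with
$$e^{2ik\ell\la}\int e^{i\la(\pm\sum z_i^m\pm\sum z_i'^m)}V(z)^2V(z')^2\,b(z,z';\la)\,dz\,dz',$$
where $b$ is classical with nonzero leading value at the origin. Expand $b$ in a Taylor series, and evaluate the resulting one-dimensional integrals by rotating the contour, as we may because $m$ is even. The leading term of the integral is a nonzero multiple of
$$\la^{-2k^2/m}\Big(\int_{\RR^k}e^{-\sum z_i^m}V(z)^2\,dz\Big)^2.$$
Hence $s_{2k\ell}=2k^2/m$. This sequence is strictly convex, and its successive slopes are $(2k-1)/(m\ell)$.
\end{proof}

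\subsection{Passing to infinite order}
Let $q$ be smooth, even, positive away from $0$, equal to $s^2$ near $0$ and to $1$ outside $[-1,1]$. Put
$$\omega_8=q^3,\qquad\omega_{m+2}(s)=\omega_m(s)\,q(s/\ep_m)\quad(m=8,10,\dots).$$
Then $\omega_m$ vanishes to order $m-2$, and $\omega_{m+2}-\omega_m\to0$ in $C^{m-3}$ as $\ep_m\to0$. We require both $\ep_m$ and this norm to be at most $2^{-m}$. A single $L$ then works for all $m$. The $\omega_m$ converge in $C^\infty$ to a function $\omega_\infty$. It is positive away from $0$, because the sequence is eventually constant near each $s\neq0$. So $X_{\omega_\infty}$ satisfies (N) and has only strict passages.

The Laplacian of $X_\omega$ is $|\nabla u|^{-2}$ times that of the flat double cover. As an operator on a fixed domain, $P$ therefore depends continuously in norm on $\omega\in C^5$. By the operator version of Rouch\'e's theorem, any finite set of resonances persists, with arbitrarily small displacement, under a sufficiently small change of $\omega$.

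At stage $m$, use Theorem~\ref{thm:main} and Proposition~\ref{prop:allnu} to choose, for each $k\leq m^2$, a resonance of $X_{\omega_m}$ with
$$\Re\la>m,\qquad\Big|\frac{-\Im\la}{\log\Re\la}-\frac{2k-1}{m\ell_m}\Big|<\frac1m,$$
where $\ell_m\in[L,3L]$ is the edge length. Take $\ep_m,\ep_{m+2},\dots$ so small that $X_{\omega_\infty}$ still has a resonance in each of these open sets. This imposes only finitely many conditions on each $\ep_j$. As $m\to\infty$, the numbers $(2k-1)/(m\ell_m)$, $k\leq m^2$, become dense in $[0,\infty)$. Hence $X_{\omega_\infty}$ has the property stated in Theorem~\ref{thm:counter}.\qed

\appendix

\section{Quasimodes near a cone point}

Here the metric need not be of product type, and $\la$ is real. For product cones, a complete expansion of the diffracted wave is due to Yang \cite{Ya}.

\begin{prop}\label{prop:quasi}
There are integers $l_k$ such that, for every $f\in C^\infty(Y)$,
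$$\cS f\sim-ie^{-i\pi B}f+\sum_{k\geq1}\sum_{l\leq l_k}\la^{-k}(\log\la)^lf_{kl}\quad\text{in }L^2(Y),\qquad f_{kl}\in C^\infty(Y).$$
\end{prop}

\begin{proof}
Let $x=\la r$ and $\mathsf L=-\partial_x^2+x^{-2}(B^2-\frac14)-1$. Fix $\ep\in(0,1)$ below the smallest positive eigenvalue of $B$. Estimates as $x\to0$ or $x\to\infty$ are understood to be stable under $x\partial_x$ and $\partial_y$, and likewise for $r\to0$. Say that $v(x,y)$ has \emph{degree} $k$ if, for large $x$, it equals $\sum_\pm e^{\pm ix}v_\pm$, where $v_\pm$ have expansions in $x^j(\log x)^l$ with integers $j\leq k$, finitely many $l$ for each $j$, and coefficients in $C^\infty(Y)$.

\emph{Step 1: the model equation.} Suppose $w=O(x^{-1/2})$ at $0$ and $w$ has degree $k-1$, with $k\geq0$. We claim that $\mathsf Lv=w$ has a solution of degree $k$ that is $O(x^{1/2+\ep})$ at $0$.

At infinity, the leading part of $e^{\mp ix}\mathsf Le^{\pm ix}$ is $\mp2i\partial_x$. So we can solve formally there, and by Borel summation assume that $w$ decreases rapidly. Now separate variables. For an eigenvalue $\nu>0$ of $B$, use the Green function
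$$\tfrac{i\pi}2\sqrt{xx'}\,J_\nu(\min(x,x'))\,H^{(1)}_\nu(\max(x,x')).$$
It is bounded by $C\sqrt{xx'}$ uniformly in $\nu\geq\ep$, since $|H_\nu^{(1)}|$ is decreasing and $J_\nu H_\nu^{(1)}$ is uniformly bounded \cite{Ol}. Thus $\tilde v_\nu=x^{-1/2}v_\nu$ is bounded. On $(0,1]$ it satisfies $(\nu^2-(x\partial_x)^2)\tilde v_\nu=O(x)$, and so it is $O(x^\ep)$ by the maximum principle.

On $x\geq1+\nu^2$ the potential has uniformly bounded integral. Volterra iteration there gives the expansion at infinity, with coefficients and remainders bounded polynomially in $\nu$. On $1\leq x\leq1+\nu^2$ such remainder bounds are immediate. Derivatives are estimated from the equation. The components of $w$ decrease rapidly in $\nu$, so we can sum over the modes. If $\nu=0$ occurs, we solve that one equation from $x=0$, obtaining $O(x^{3/2})$. This proves the claim.

The same estimates, starting from $|J_\nu|\leq1$, apply to
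$$v_0=\sqrt{2\pi x}\,J_B(x)\,e^{-i\pi(B/2+1/4)}f.$$
This function solves $\mathsf Lv_0=0$ and lies in $x^{1/2}\ker B+O(x^{1/2+\ep})$ at $0$. It has degree $0$, with leading part $e^{-ix}f-ie^{ix}e^{-i\pi B}f$.

\emph{Step 2: the inner expansion.} Write $Q(r)=\sum_{i\leq l}r^iQ_i+r^{l+1}\tilde Q_l(r)$ in \eqref{eq:Lap}. By Step 1 we can solve successively
$$\mathsf Lv_j=-\sum_{i=1}^jx^{i-2}Q_iv_{j-i},\qquad j\geq1,$$
with $v_j$ of degree $j-1$ and $O(x^{1/2+\ep})$ at $0$. For large $N$, let $u_N=\sum_{j\leq2N}\la^{-j}v_j(\la r)$. Then
$$(\Delta-\la^2)u_N=r^{2N-1}\sum_{j\leq2N}x^{-j}\tilde Q_{2N-j}(r)v_j(x).$$
This is in $L^2$ near $Y$, and $u_N$ has finite energy there. So $u_N$ is locally in the Friedrichs domain.

\emph{Step 3: the outer correction.} Insert the expansions of the $v_j$ at infinity. Modulo $O(\la^{1-N})$ in $L^2(r<2a)$, the error becomes
$$\sum_\pm e^{\pm i\la r}\sum_{0\leq k<N}\la^{-k}w_{\pm,k}.$$
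Here $w_{\pm,k}$ is a polynomial in $\log\la$ with coefficients $O(r^{2N-3/2-k})$. (On $x\leq1$ both the error and this sum are $O(\la^{1-N})$ in $L^2$.) Set $b_{\pm,0}=0$ and integrate
$$\pm2i\partial_rb_{\pm,k+1}=w_{\pm,k}+\Delta b_{\pm,k}$$
from $r=0$. The coefficients of $b_{\pm,k}$ are $O(r^{2N+1/2-k})$. Hence
$$u=u_N+\sum_\pm e^{\pm i\la r}\sum_{k\leq N}\la^{-k}b_{\pm,k}$$
is still locally in the domain, and $(\Delta-\la^2)u=O(\la^{1-N})$.

\emph{Step 4: conclusion.} On $\cA$, $u$ is a sum of two WKB solutions. So $u=\cE_-f_-+\cE_+f_++O(\la^{C-N})$, where $f_\pm$ are finite sums of terms $\la^{-k}(\log\la)^l$ with smooth coefficients. Since $v_j$ has degree $j-1$ for $j\geq1$, the terms with $k=0$ are $f$ in $f_-$ and $-ie^{-i\pi B}f$ in $f_+$. Lemma~\ref{lem:scatter} gives $\cS f_-=f_++O(\la^{C-N})$.

Apply the same construction to the coefficients of $f_--f$, and repeat. Each repetition gains a factor $\la^{-1}$, up to logarithms, so finitely many give the expansion of $\cS f$ modulo $O(\la^{C-N})$. The powers of $\log\la$ produced are bounded independently of $f$, and $N$ is arbitrary.
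\end{proof}

\section{Oscillatory integrals}

The following lemma reduces a phase of finite type to an analytic one, for which the expansion is classical \cite{At,Ma}.

Let $w=(w',\rho)\in\RR^d\times[0,\infty)^p$ and $\omega\in\RR^{d'}$, and let $\nabla_b=(\partial_{w'},\partial_\omega,\rho_j\partial_{\rho_j})$. Let $\Phi(w,\omega)$ be smooth and real, with $\Phi(0,\omega)=0$, and suppose that its Taylor coefficients at $w=0$ are analytic in $\omega$. Assume that $|\nabla_b\Phi|\geq c_1|w|^{m_1}$, $m_1\geq1$, near a fixed compact set. For $b$ supported in that set, put
$$I(b)=\int e^{i\la\Phi}\,b\,\prod_j\rho_j^{s_j}(\log\rho_j)^{l_j}\,dw\,d\omega,\qquad0\leq s_j\in\mathbb Q,\quad l_j\in\mathbb N_0.$$

\begin{lemma}\label{lem:osc}
Let $\delta=1/(4m_1)$, and let $\chi$ have bounded derivatives of all orders and equal $1$ near $0$.
\begin{enumerate}
\item $I(b)-I(\chi(\la^\delta w)b)=O(\la^{-N/2}\|b\|_{C^N})$ for every $N$.
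\item If $b\in C^N$ vanishes to order $N$ on $\{w=0\}$, then $I(b)=O(\la^{-\delta N}\|b\|_{C^N})$.
\item If $b$ is smooth, then $I(b)\in\cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), integrate by parts $N$ times with $(i\la)^{-1}|\nabla_b\Phi|^{-2}\nabla_b\Phi\cdot\nabla_b$. This vector field is tangent to each $\{\rho_j=0\}$ and preserves the form of the weights, so there are no boundary terms. Each step gains $\la^{-1+2m_1\delta}=\la^{-1/2}$. Part (2) follows by taking $\chi$ compactly supported.

For (3), let $\Phi_N$ be the Taylor polynomial of $\Phi$ in $w$, of degree $N>m_1$. It is analytic, and satisfies the same lower bound near $w=0$ with a smaller constant. Apply (1) to both phases. It shows that, modulo $O(\la^{1-\delta N})$, we may replace $\Phi$ by $\Phi_N$ and cut $b$ off to an arbitrarily small fixed neighborhood of $\{w=0\}$.

Now apply resolution of singularities, in the form given in \cite{At}, to $\Phi_N\rho_1\cdots\rho_p$. After a partition of unity, the integral becomes a finite sum of terms
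$$\int_{u_i\geq0}e^{\pm i\la u^\alpha}u^\gamma(\log u)^l\,\tilde b(u)\,du,\qquad\tilde b\in C_c^\infty,$$
with multi-indices $\alpha,l$ and rational $\gamma_i\geq0$. We have $\alpha\neq0$ because $\Phi_N$ vanishes on $\{w=0\}$.

The Mellin transform $\int u^{z\alpha+\gamma}(\log u)^l\tilde b\,du$ is meromorphic in $z$, with a discrete set of rational poles, and decreases rapidly in vertical strips. Both facts follow by integration by parts. So the pushforward of the amplitude under $t=u^\alpha$ is smooth for $t>0$, has bounded support, and has a differentiable expansion at $t=0$ in rational powers of $t$ and integer powers of $\log t$. Its Fourier transform belongs to $\cL$. Since $N$ is arbitrary, $I(b)\in\cL$.
\end{proof}

\end{document}
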